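# Area-minimizing hypersurfaces without tangent cones in the Heisenberg groups $\mathbb H^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $n$, the sub-Riemannian Heisenberg group $\mathbb H^n$ contains an area-minimizing boundary which turns about the origin like a logarithmic spiral. It has a circle of different blow-ups, and none of them is a cone. The same sets are the blow-downs of a smooth complete area-minimizing hypersurface without characteristic points. Hence there is no monotonicity formula in $\mathbb H^n$ with the usual equality case.

## 1. Introduction

The study of area-minimizing hypersurfaces in Euclidean space begins with the monotonicity formula. The area ratio in balls increases with the radius, and it is constant only for cones. So all blow-ups and blow-downs are cones, and both the regularity problem and the Bernstein problem reduce to the classification of minimizing cones. By a theorem of Simon [S1], a tangent cone to a minimizing boundary is also unique if it is smooth outside its vertex.

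In the first Heisenberg group the Bernstein problem was solved without this tool. Using the ruling by horizontal lines, Hurtado, Ritoré and Rosales [HRR] showed that a complete, orientable, connected, stable $C^2$ surface in $\mathbb H^1$ is a plane or is congruent to the paraboloid $t=xy$; see also [DGNP]. All these surfaces turn out to be cones for the intrinsic dilations. Minimizing cones of lower regularity are studied in [NR].

For $n\ge2$ there is no ruling, and there are more minimizers. Non-flat entire minimizing intrinsic graphs were found in [BSV] for $n\ge5$, and recently by Giovannardi and Verzellesi [GV] for all $n\ge2$. One would therefore like to organize minimizers by their cones at infinity, and singularities by their tangent cones. This requires knowing that such cones exist. A monotonicity formula was obtained in [DGN] for graphical strips in $\mathbb H^1$. The absence of a general one is pointed out in [MS] as an obstacle in the regularity theory, and in [GV] as an obstacle in the Bernstein problem.

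In this paper we show that the obstacle cannot be removed. In Theorem 7.1 we prove the following result.

> *For all large $n$ there is a perimeter minimizer $E\subset\mathbb H^n$, smooth and non-characteristic outside the origin, which is not a cone and on which dilations act as rotations. Its blow-ups at the origin form a circle of sets, none of which is a cone. These sets are also the blow-downs of a smooth, complete, non-characteristic, area-minimizing hypersurface.*

It follows that no quantity whatsoever can be monotone under dilations on all minimizers and constant only on cones (Corollary 7.2). The perimeter is the standard one. Our proof gives no explicit bound on $n$ and leaves the low dimensions open. For non-unique tangent maps in a problem which does have a monotonicity formula, see White [W].

The proof has three steps. First, we reduce the minimal surface equation for a class of spiral hypersurfaces to an equation for closed hypersurfaces in a fixed space $\mathbb R^l$. For large $n$ it is a small perturbation of the self-shrinker equation, and the angular velocity $\omega$ of the spiral is one of the unknowns.

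Second, we find a closed self-shrinker which survives the perturbation only with $\omega\ne0$. It is a thin tube around a product of two spheres of large and slightly different dimensions. Shrinkers of this topological type were constructed by McGrath [M] and Riedler [R] for equal dimensions. We need to prove non-degeneracy and to compute the effect of the perturbation to second order.

Third, we show that the spiral minimizes area, by a sub-calibration as in De Philippis and Paolini [DP]. We then construct a smooth minimizer on one side of it, in the spirit of Hardt and Simon [HS].

Some other ideas are borrowed. That elliptic problems in many variables approximate parabolic ones is a known principle [P, §6], [D]. Clifford systems were used to produce isoparametric functions in [FKM]. Drift along a group orbit is familiar in equivariant dynamics [Kr].

The paper is organized as follows. Section 2 contains background material, and Section 3 the reduction. In Section 4 we construct the shrinker and prove that it is non-degenerate. In Section 5 we obtain the rotating solutions. Section 6 deals with minimality, and the main result is stated and proved in Section 7.

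## 2. Preliminaries

### 2.1. The Heisenberg group

The group $\mathbb H^n$ is $\mathbb C^n\times\mathbb R$ with the product
$$(z,t)*(z',t')=\Big(z+z',\,t+t'+\operatorname{Im}\sum z_j\bar z_j'\Big).$$
We identify horizontal vectors with elements of $\mathbb C^n$ by means of the usual left invariant orthonormal frame, and $\langle\cdot,\cdot\rangle$ is the real scalar product. The horizontal gradient and the sub-Laplacian are
$$\nabla_h\phi=\nabla_z\phi-iz\,\partial_t\phi,\qquad \Delta_h=\operatorname{div}\nabla_h .$$
The dilations are $r\cdot(z,t)=(rz,r^2t)$, $r>0$. A set is a *cone* if it is invariant under them. The *blow-ups* (at the origin) and the *blow-downs* of a set $E$ are the $L^1_{loc}$ limits of sequences $r_j\cdot E$ with $r_j\to\infty$ and $r_j\to0$, respectively. A point of a smooth hypersurface is *characteristic* if the tangent space there is horizontal.

### 2.2. Perimeter and sub-calibrations

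The perimeter $P(E;\Omega)$ is the supremum of $\int_E\operatorname{div}V$ over horizontal fields $V\in C^1_0(\Omega)$ with $|V|\le1$, see [FSS]. A set $E$ of locally finite perimeter is a *minimizer* if $P(E;\Omega)\le P(E';\Omega)$ whenever $\Omega$ is bounded and open and $E\triangle E'\Subset\Omega$.

We shall write $z=(\zeta,w)\in\mathbb C^m\times\mathbb C^N$ and $O=\{w\neq0\}\subset\mathbb H^n$.

**Lemma 2.1.** *Let $E\subset O$ be an open set of locally finite perimeter. Suppose that $\partial E\cap O$ is a smooth non-characteristic hypersurface carrying all the perimeter. Let $V$ be a measurable horizontal field on $O$ with $|V|\le1$, smooth near $\overline E\cap O$, and equal to the outer horizontal unit normal on $\partial E\cap O$. If $\operatorname{div}V\le0$ in $E$, and $\operatorname{div}V\ge0$ in $O\setminus\overline E$ as a distribution, then $E$ is a minimizer.*

*Proof.* Take cut-off functions $\chi_k(w)\uparrow1$ on $O$, vanishing near $w=0$, with $\int_\Omega|\nabla\chi_k|\to0$. If $V$ is smooth and $E\triangle E'\Subset\Omega$, then
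$$P(E';\Omega)-\int_\Omega\chi_k\,dP(E;\cdot)\ \ge\ \int(\mathbf 1_{E'}-\mathbf 1_E)\operatorname{div}(\chi_kV)\ \ge\ -\int_\Omega|\nabla\chi_k| .$$
In general we first mollify the components of $V$ by averaging left translates. This keeps $|V|\le1$, and keeps the other hypotheses up to errors tending to zero uniformly on $\overline\Omega\cap\operatorname{supp}\chi_k$. So the inequality between the outer terms persists. Let $k\to\infty$. $\square$

### 2.3. The mean curvature of an operator

For an operator $\mathcal A=a:\nabla^2+b\cdot\nabla$, put $\Gamma(\phi,\psi)=a(d\phi,d\psi)$. Where $\Gamma(\Phi,\Phi)>0$ we define
$$\mathcal H_{\mathcal A}(\Phi)=\mathcal A\Phi-\frac{\Gamma(\Phi,\Gamma(\Phi,\Phi))}{2\Gamma(\Phi,\Phi)} .\tag{2.1}$$
On $\{\Phi=0\}$ we have $\mathcal H_{\mathcal A}(f\Phi)=f\mathcal H_{\mathcal A}(\Phi)$ for $f>0$. So $\mathcal H_{\mathcal A}=0$ is an equation for hypersurfaces.

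Since $\mathcal H_{\Delta_h}(\Phi)=|\nabla_h\Phi|\operatorname{div}(\nabla_h\Phi/|\nabla_h\Phi|)$, the operator $\Delta_h$ gives the minimal hypersurfaces of $\mathbb H^n$. The operator
$$\mathcal A_0=\Delta-y\cdot\nabla\qquad\text{on }\mathbb R^l$$
gives the *self-shrinkers*, that is, the critical points of area with weight $e^{-|y|^2/2}$. The Jacobi operator $L$ of a shrinker is self-adjoint for this weight. We call a closed shrinker *non-degenerate* if every element of $\ker L$ is induced by an infinitesimal rotation of $\mathbb R^l$.

## 3. Spiral hypersurfaces. Reduction of the equation

Fix $l\ge6$ and $\omega\in\mathbb R$. Let $n=m+N$, with $m\ge2$ and $N$ a multiple of $2^l$, and put
$$\varepsilon=m^{-1/2},\qquad\delta=N^{-1/2}.$$
Choose anticommuting Hermitian involutions $I_5,\dots,I_l$ of $\mathbb C^N$, as a direct sum of at least two copies of a Clifford module. They are traceless. We define $\pi=(y,s):O\to\mathbb R^l\times\mathbb R$ by $s=\log|w|^2$ and
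$$y_1+iy_2=\frac{\varepsilon e^{i\omega s}}{\delta^2|w|^2}\sum_k\zeta_k^2,\quad y_3=\frac{\varepsilon|\zeta|^2}{\delta^2|w|^2}-\frac1\varepsilon,\quad y_4=\frac{-2t}{\delta|w|^2},\quad y_j=\frac{\langle I_jw,w\rangle}{\delta|w|^2}\ \ (j\ge5).$$
The *spiral dilations*
$$(\zeta,w,t)\mapsto(r^{1-i\omega}\zeta,\ rw,\ r^2t)\tag{3.1}$$
fix $y$ and add $2\log r$ to $s$.

Let $B\subset\mathbb R^l$ be a ball. On $\pi^{-1}(B\times\mathbb R)$ we have $|\zeta|^2+|t|\le C|w|^2$. The maps $\zeta\mapsto\sum\zeta_k^2$ and $w\mapsto(\langle I_jw,w\rangle)_j$ take the unit spheres onto closed unit balls. For the second map, combine eigenvectors of the operators $\sum a_jI_j$ in two copies of the module. Hence the image of $\pi$ contains $B\times\mathbb R$ if $\varepsilon$ and $\delta$ are small.

On $\mathbb R^l$ we consider
$$K=y_1\partial_2-y_2\partial_1,\qquad C(y):\nabla^2=y_3(\partial_1^2+\partial_2^2+\partial_3^2)+2(y_1\partial_1+y_2\partial_2)\partial_3,$$
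$$\mathcal S=S(y):\nabla^2=\varepsilon\,C(y):\nabla^2+2\delta\,\partial_4K,\qquad \mathcal A_{\varepsilon,\delta}=\mathcal A_0+\mathcal S.\tag{3.2}$$
Here $C(y)$ and $S(y)$ are symmetric matrices, linear in $y$. The tensor $C$ is totally symmetric.

**Lemma 3.1.** *For any function $\Psi(y,s)$ we have $\mathcal H_{\Delta_h}(\Psi\circ\pi)=4N|w|^{-2}\,\mathcal H_{\mathcal D}(\Psi)\circ\pi$, where*
$$\mathcal D=\mathcal A_{\varepsilon,\delta}+\omega K+\partial_s+\delta^2\mathcal R .\tag{3.3}$$
*The second order operator $\mathcal R$ has no zeroth order term. Its coefficients are polynomials in $(y,\omega,1/\varepsilon)$, and that of $\partial_s^2$ is $1$. It is invariant under $(y_1,y_2)\mapsto-(y_1,y_2)$ and under orthogonal maps of $(y_5,\dots,y_l)$. Moreover $|\nabla_h(\Psi\circ\pi)|^2=4N|w|^{-2}\,\Gamma_{\mathcal D}(\Psi,\Psi)\circ\pi$.*

*Proof.* Suppose first that $\omega=0$. Put $H_0=|w|^2$ and $H_k=|w|^2y_k$. Then $\Delta_hH_0=4N$ and $\Delta_hH_k=0$ for $k\ge1$. Let $[k,k']=\langle\nabla_hH_k,\nabla_hH_{k'}\rangle/(4N|w|^2)$. With $j\ge5$, the non-zero products are
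$$[1,1]=[2,2]=1+\varepsilon y_3,\quad[3,3]=1+\varepsilon y_3+\tfrac{\delta^2}{\varepsilon^2},\quad[4,4]=1+\tfrac{\delta^2}{\varepsilon^2}(1+\varepsilon y_3),\quad[j,j]=1,$$
$$[1,3]=\varepsilon y_1,\quad[2,3]=\varepsilon y_2,\quad[1,4]=-\delta y_2,\quad[2,4]=\delta y_1,$$
$$[3,j]=-\tfrac{\delta^2}\varepsilon y_j,\quad[0,0]=\delta^2,\quad[0,3]=-\tfrac{\delta^2}\varepsilon,\quad[0,j]=\delta^2y_j .$$
By the chain rule, the operator $\mathcal D=\frac{|w|^2}{4N}\big(\Delta_h+\frac12\langle\nabla_hs,\nabla_h\,\cdot\,\rangle\big)$ acts on functions of $(y,s)$ and has the form (3.3). Its first order term compensates for the factor $|w|^2=e^s$ in (2.1). Passing to general $\omega$ replaces $\partial_s$ by $\partial_s+\omega K$. $\square$

Thus a closed hypersurface $\{\Phi(y)=0\}$ on which $\mathcal H_{\mathcal D}(\Phi)=0$ lifts to a minimal hypersurface invariant under (3.1). We look for a solution with $\omega\ne0$ to which $K$ is not everywhere tangent. In Sections 4 and 5 we regard $\varepsilon$ and $\delta$ as real parameters.

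## 4. A non-degenerate closed self-shrinker

Let $l=p_1+p_2$. Split the span of $e_5,\dots,e_l$ orthogonally as $W_1\oplus W_2$ with $\dim W_a=p_a-2$. Given an angle $\alpha$, let $\Pi_1,\Pi_2$ be the orthogonal projections onto
$$V_1=\operatorname{span}(e_1,\ e_3\cos\alpha+e_4\sin\alpha)\oplus W_1,\qquad V_2=\operatorname{span}(e_2,\ -e_3\sin\alpha+e_4\cos\alpha)\oplus W_2 .$$
We write $x=(y_1,\dots,y_4)$, $\beta_a=(2/p_a)^{1/2}$ and $\beta=|(\beta_1,\beta_2)|$. The ratio $p_2/p_1$ will be fixed and close to $1$, and $\beta$ will be small. The indices $a,b,c$ take the values $1,2$.

### 4.1. Hypersurfaces fibred by convex curves

Put $Q_a=\frac12(|\Pi_ay|^2-p_a)+q_a(x)$. We treat two cases together, each depending on two *auxiliary parameters*.

* **(I)** $\mathcal A=\mathcal A_0$ and $q_a=\epsilon_aP$, where $P(x)$ is a harmonic quadratic form. The parameters are $\epsilon_1,\epsilon_2$.
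* **(II)** $\mathcal A=\mathcal A_{\varepsilon,\delta}$ and $q_a=-\operatorname{tr}(\Pi_aS(y))=-\varepsilon\gamma_ay_3$, where $\gamma_1=1+\cos^2\alpha$ and $\gamma_2=1+\sin^2\alpha$. The parameters are $\varepsilon,\delta$.

In both cases $\mathcal AQ_a=-2Q_a$. Define
$$\sigma_{ab}=\Gamma(Q_a,Q_b)-\delta_{ab}(2Q_a+p_a),\qquad X_a\phi=\Gamma(Q_a,\phi)\quad\text{for }\phi=\phi(x).$$
These objects involve only $x$ and do not depend on $p_1,p_2$. The polynomials $\sigma_{ab}$ have degree at most $3$ and vanish when the auxiliary parameters do. On polynomials in $x$ the operator $\mathcal A$ is triangular with respect to the degree. It is diagonalizable, with eigenvalues $0,-1,-2,\dots$. We denote by $\mathcal P_d$ the projection onto the eigenspace of $-d$.

Let $F_a=\beta_aQ_a$, $M_{ab}=\frac12\beta_a\beta_b\sigma_{ab}$ and $D_a=\frac12\beta_aX_a$. Let $T$ be the symmetric $3$-tensor on $\mathbb R^2$ whose only non-zero entries are $T_{aaa}=\beta_a$. On functions of $(F,x)$ the cometric $g=\frac12\Gamma$ satisfies
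$$\big(g(dF_a,dF_b)\big)=G:=I+T(F)+M,\qquad g(dF_a,d\phi(x))=D_a\phi .$$

Put $\nu=(\cos\theta,\sin\theta)$ and $\tau=\nu'$, where primes denote $\theta$-derivatives. Subscripts $\nu,\tau$ denote contractions. A function $h(\theta,x)$ close to $1$ defines the hypersurface $F=h\nu+h'\tau$ of $\mathbb R^l$, with defining function $\Phi=\max_\theta(\langle F,\nu\rangle-h)$. Along it, in the variables $(F,x)$,
$$d\Phi=(\nu,-\nabla_xh),\qquad\nabla^2\Phi=\frac{\varpi\otimes\varpi}{h+h''}-\nabla_x^2h,\qquad\varpi:=(\tau,-\nabla_xh').$$
So, with $Y=g(d\Phi,\cdot)$, the quantity $\mathcal E(h):=\frac12\mathcal H_{\mathcal A}(\Phi)$ is
$$\mathcal E(h)=\frac1{h+h''}\Big(g(\varpi,\varpi)-\frac{g(\varpi,d\Phi)^2}{g(d\Phi,d\Phi)}\Big)-h-\frac12\mathcal Ah+\frac{\nabla_x^2h(Y,Y)-\frac12(\partial_Yg)(d\Phi,d\Phi)}{g(d\Phi,d\Phi)} .\tag{4.1}$$
If all $x$-derivatives are dropped, this becomes
$$\mathcal K(h,M)=\frac{\det G}{G_{\nu\nu}(h+h'')}-h-\frac{T(G\nu,\nu,\nu)}{2G_{\nu\nu}} .\tag{4.2}$$
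Write $h=1+v$, $\kappa=v+v''$ and $J=T(\nu)+M$. Up to cubic terms in $(v,T,M)$,
$$\mathcal K=J_{\tau\tau}-\tfrac12T_{\nu\nu\nu}-v''-2v+vT_{\nu\tau\tau}+v'T_{\tau\tau\tau}-J_{\nu\tau}\big(J_{\nu\tau}+\tfrac12T_{\nu\nu\tau}\big)+\kappa(\kappa-J_{\tau\tau}).\tag{4.3}$$

The operator $\partial_\theta^2+2$ is invertible on the circle. By the implicit function theorem, $\mathcal K(h,0)=0$ has a solution $h_0=1+v_1+O(\beta^2)$, smooth in $(\theta,\beta_1,\beta_2)$, where
$$v_1''+2v_1=T_{\nu\tau\tau}-\tfrac12T_{\nu\nu\nu}.\tag{4.4}$$
For vanishing auxiliary parameters, $h_0$ defines an embedded self-shrinker $\Sigma_\alpha\cong S^1\times S^{p_1-1}\times S^{p_2-1}$, invariant under $O(V_1)\times O(V_2)$.

Let $\kappa_1=v_1+v_1''$. The coefficients of $\beta_1$ in the functions we need are
$$\begin{gathered}T_{\nu\nu\nu}:\ \tfrac14(3\cos\theta+\cos3\theta),\qquad T_{\nu\nu\tau}:\ -\tfrac14(\sin\theta+\sin3\theta),\qquad\kappa_1:\ -\tfrac37\cos3\theta,\\ T_{\nu\tau\tau}:\ \tfrac14(\cos\theta-\cos3\theta),\qquad T_{\tau\tau\tau}:\ -\tfrac14(3\sin\theta-\sin3\theta).\end{gathered}\tag{4.5}$$
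Those of $\beta_2$ follow by exchanging the two axes.

From now on we expand in the auxiliary parameters. We say that an expression is $O(\beta^k)$ if each of its Taylor coefficients is a polynomial in $x$, of degree bounded independently of $\beta$, whose coefficients are smooth in $(\theta,\alpha,\beta_1,\beta_2)$ and vanish to order $k$ at $\beta=0$. The Taylor coefficients of (4.1) are indeed polynomials in $x$ if those of $h$ are. This is because the denominators do not depend on $x$ when $h=h_0$ and the auxiliary parameters vanish.

Let $\mathring M$ be the traceless part of $M$. Put
$$\mathcal W=\sum_dc_d\mathcal P_d,\qquad c_d=\frac14+\frac4{4+d},\qquad\text{so that}\quad c_1=\frac{21}{20},\quad c_2=\frac{11}{12},\quad c_3=\frac{23}{28}.$$

**Lemma 4.1.** *In cases* (I) *and* (II) *there is a function $h=h_0+O(\beta^2)$, equal to $h_0$ when the auxiliary parameters vanish, such that $\mathcal E(h)=R_1\cos\theta+R_2\sin\theta+O(\beta^4)$. Here*
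$$R_1=\mathcal P_2\Big[-\frac{41}{336}\beta_1(M_{11}-M_{22})+\frac{19}{42}\beta_2M_{12}-\frac14D_1\operatorname{tr}M-\sum_bD_b\mathcal W\mathring M_{1b}\Big],\tag{4.6}$$
*and $R_2$ is obtained by exchanging the indices $1$ and $2$ in $\beta$, $M$ and $D$.*

*Proof.* Let $h=h_0+u$ with $u=O(\beta^2)$. Recall that $T$ and $D_a$ are $O(\beta)$, and $M$ is $O(\beta^2)$. From (4.1) and (4.3) we get
$$\mathcal E(h)=M_{\tau\tau}-u''-2u-\tfrac12\mathcal Au+\big\{\mathcal B-2D_\tau u'-\tfrac12D_\nu M_{\nu\nu}\big\}+O(\beta^4),$$
$$\mathcal B=uT_{\nu\tau\tau}+u'T_{\tau\tau\tau}-\tfrac52M_{\nu\tau}T_{\nu\nu\tau}-\kappa_1M_{\tau\tau}+(u+u'')(2\kappa_1-T_{\nu\tau\tau}).$$
On the $j$-th Fourier mode in the range of $\mathcal P_d$, the operator $-\partial_\theta^2-2-\frac12\mathcal A$ is multiplication by
$$j^2-2+d/2 .\tag{4.7}$$
This vanishes only for $(j,d)=(0,4)$ and $(1,2)$. The terms of order $\beta^2$ are therefore cancelled by
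$$u=\sum_{d\le3}\mathcal P_d\Big(\frac{\operatorname{tr}M}{4-d}-\frac{2\mathring M_{\tau\tau}}{4+d}\Big),\qquad u'=\sum_{d\le3}\frac4{4+d}\mathcal P_dM_{\nu\tau}.$$
With this choice the braces are of order $\beta^3$ and contain only odd Fourier modes. A correction of order $\beta^3$ removes all of them except the component $(j,d)=(1,2)$, which we now compute.

The first Fourier modes of $\tau_bM_{\nu\tau}$ and of $\nu_bM_{\nu\nu}$ are $\frac12(\mathring M\nu)_b$ and $\frac12(\mathring M\nu)_b+\frac12\nu_b\operatorname{tr}M$. This gives the last two terms of (4.6). Since $\mathcal P_2(u+u'')=\mathcal P_2M_{\tau\tau}$,
$$\mathcal P_2\mathcal B=\mathcal P_2\Big[\big(\kappa_1-\tfrac43T_{\nu\tau\tau}\big)\mathring M_{\tau\tau}+\big(\tfrac23T_{\tau\tau\tau}-\tfrac52T_{\nu\nu\tau}\big)M_{\nu\tau}+\tfrac12\kappa_1\operatorname{tr}M\Big].$$
We have $\mathring M_{\tau\tau}=-\mathring M_{11}\cos2\theta-M_{12}\sin2\theta$ and $M_{\nu\tau}=-\mathring M_{11}\sin2\theta+M_{12}\cos2\theta$. By (4.5), the coefficient of $\beta_1$ in the first mode of the bracket is
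$$\big(\tfrac3{14}+0+\tfrac16-\tfrac58\big)\mathring M_{11}\cos\theta+\big(-\tfrac3{14}+\tfrac13+\tfrac13+0\big)M_{12}\sin\theta=-\tfrac{41}{168}\mathring M_{11}\cos\theta+\tfrac{19}{42}M_{12}\sin\theta .$$
The coefficient of $\beta_2$ follows by symmetry. $\square$

### 4.2. The Jacobi operator

Let $\mathcal L$ be the linearization of $\mathcal E$ at $h_0$, for vanishing auxiliary parameters. It is conjugate to $-\frac12L$ by a positive function. By (4.1) it differentiates in $x$ only through $\Delta$ and the Euler operators $Z_a=\langle\Pi_ay,\nabla\rangle$.

**Proposition 4.2.** *If $p_2/p_1$ is close enough to $1$ and $\beta$ is small, then $\Sigma_\alpha$ is non-degenerate.*

*Proof.* We decompose functions on $\Sigma_\alpha$ into spherical harmonics of bidegree $i=(i_1,i_2)$ on $V_1\times V_2$. Each bidegree is represented by a harmonic polynomial $P(x)$. We have $\mathcal L(u(\theta)P)=(\mathcal L_iu)P$, where the ordinary differential operator $\mathcal L_i$ tends to $-\partial_\theta^2-2+\frac12(i_1+i_2)$ as $\beta\to0$. So $\mathcal L_i$ is invertible if $i_1+i_2\in\{0,1,3\}$, and it has positive spectrum if $i_1+i_2=5$.

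On bidegree $i$, the operator $L$ is its invariant part minus $\sum_ai_a(i_a+p_a-2)/|\Pi_ay|^2$. This sum increases with each $i_a$, so there is no kernel for $i_1+i_2\ge5$. Two cases remain.

*The case $i_1+i_2=2$.* Here $\mathcal L_i$ has a two-dimensional spectral subspace near $0$, which converges to the first Fourier modes. We take the linear term of Lemma 4.1 in case (I), with $\epsilon_a=A_a/\beta_a$. Then
$$M_{ab}=\big(\tfrac12\beta_ai_aA_b+\tfrac12\beta_bi_bA_a-\delta_{ab}\beta_aA_a\big)P,\qquad D_aP=\tfrac12\beta_ai_aP .$$
In the unperturbed coordinates, the support function varies by $u_AP$ with $u_A=-\langle A,\nu\rangle+O(\beta)$. The lemma gives $\mathcal L_iu_A=\beta_1^2\langle\mathsf M_iA,\nu\rangle+O(\beta^3)$, where the matrix $\mathsf M_i$ depends continuously on $\beta_2/\beta_1$. For $\beta_1=\beta_2$, formula (4.6) yields
$$\mathsf M_{(2,0)}=\frac1{336}\begin{pmatrix}-279&41\\41&-115\end{pmatrix},\qquad\mathsf M_{(1,1)}=-\frac1{336}\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
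On the spectral subspace, $\mathcal L_i$ has matrix $-\beta_1^2(\mathsf M_i+O(\beta))$. So the kernel is trivial for $i=(2,0)$, and likewise for $(0,2)$. For $i=(1,1)$ it has dimension at most one, and rotations provide a non-zero element.

*The case $i_1+i_2=4$.* Now $\mathcal L_i$ has a simple eigenvalue near $0$, with eigenfunction close to $1$. Put $u=1+\psi$, with $\psi=-\frac29\kappa_1$, and $q=(\beta_1i_1,\beta_2i_2)$. Let $\mathcal K'$ be the linearization of $\mathcal K(\cdot,0)$ at $h_0$. Modulo $O(\beta^3)$, equation (4.1) gives
$$\mathcal L_iu=(\mathcal K'+2)u-q_\tau\psi'+T_{\nu\nu\tau}q_\tau-\tfrac12T_{\nu\nu\nu}q_\nu+\tfrac14q_\nu^2+\tfrac14T(q,\nu,\nu).$$
To the same order, differentiating (4.2) and using $\mathcal K(h_0,0)=0$ and (4.4), we find
$$(\mathcal K'+2)1=\frac{h_0''+v_1''+2v_1}{h_0+h_0''}-3T_{\nu\nu\tau}^2=2\kappa_1+(h_0-v_1)''-2\kappa_1^2-3T_{\nu\nu\tau}^2 .$$
From (4.3) and $\psi''=-9\psi$ we get
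$$(\mathcal K'+2)\psi=-2\kappa_1+\psi T_{\nu\tau\tau}+\psi'T_{\tau\tau\tau}-8\psi(2\kappa_1-T_{\nu\tau\tau}).$$
Thus $\mathcal L_iu=O(\beta^2)$, and the eigenvalue is the mean of $\mathcal L_iu$ over the circle, up to $O(\beta^3)$.

By (4.5), the means of $\kappa_1^2$, $\kappa_1T_{\nu\tau\tau}$ and $T_{\nu\nu\tau}^2$ are $\frac9{98}\beta^2$, $\frac3{56}\beta^2$ and $\frac1{16}\beta^2$. Also $T_{\tau\tau\tau}'=-3T_{\nu\tau\tau}$. So the mean of $(\mathcal K'+2)u$ is
$$\big(\tfrac{14}9\cdot\tfrac9{98}-\tfrac83\cdot\tfrac3{56}-\tfrac3{16}\big)\beta^2=-\tfrac3{16}\beta^2 .$$
The terms containing $q$ have mean $\sum_a\beta_a^2\big(\frac18i_a-\frac3{16}i_a+\frac18i_a^2+\frac18i_a\big)$. The eigenvalue is therefore
$$\tfrac1{16}\sum_a\beta_a^2(2i_a^2+i_a-3)+O(\beta^3).$$
It is positive, because $\sum_a(2i_a^2+i_a-3)\ge14$. $\square$

## 5. Rotating solutions

Let $\mathcal G=\{\pm1\}\times O(W_1)\times O(W_2)$, where $-1$ changes the sign of $(y_1,y_2)$. This group preserves $\Sigma_\alpha$ and all our operators. By Proposition 4.2, the $\mathcal G$-invariant part of $\ker L$ is spanned by the normal components of $K$ and $K'=y_3\partial_4-y_4\partial_3$.

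We first omit the term $\delta^2\mathcal R$ from (3.3), and we add a multiplier $\eta$:
$$\mathcal H_{\mathcal A_{\varepsilon,\delta}}(\Phi)+\omega K\Phi+\eta K'\Phi=0\qquad\text{on }\{\Phi=0\}.\tag{5.1}$$
The unknowns are $\omega$, $\eta$, and a $\mathcal G$-invariant function in $C^{4,1/2}(\Sigma_\alpha)$, orthogonal to $\ker L$, whose normal graph is $\{\Phi=0\}$. Since $L$ is self-adjoint, the linearization in these unknowns at $\varepsilon=\delta=0$ is invertible. So there is a unique small solution, and it depends smoothly on $(\alpha,\varepsilon,\delta)$.

The map $y\mapsto-y$ shows that $\omega$ and $\eta$ are unchanged when $(\varepsilon,\delta)$ is replaced by $-(\varepsilon,\delta)$. The reflection $y_2\mapsto-y_2$ shows that $\omega$ is odd in $\delta$. Hence, at $\delta=0$,
$$\omega=0,\qquad\partial_\delta\omega=\varepsilon\,\omega_2(\alpha)+O(\varepsilon^3),\qquad\eta=\varepsilon^2\eta_2(\alpha)+O(\varepsilon^4).\tag{5.2}$$

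**Proposition 5.1.** *Fix a rational ratio $p_2/p_1\neq1$ close enough to $1$. If $\beta$ is small, then $\omega_2$ does not vanish on $[\pi/6,\pi/3]$, and $\eta_2$ has opposite signs at the ends of this interval.*

*Proof.* In this proof "order" refers to the expansion in $(\varepsilon,\delta)$.

*Step 1: a formula for the multipliers.* Take $h$ from Lemma 4.1 in case (II). The first order part of $M$ is odd in $x$. So $R_1,R_2$ are of second order, and the first order part of $\mathcal E(h)$ is an odd polynomial of size $O(\beta^4)$. The operator $\mathcal L$ preserves parity and does not raise the degree. By (4.7) it is uniformly invertible on odd polynomials of bounded degree. After changing $h$ by $O(\beta^4)$, we may thus assume that $\mathcal E(h)$ has no first order part.

For fixed $p_1,p_2$ and small $(\varepsilon,\delta)$, the function $h$ defines a closed hypersurface near $\Sigma_\alpha$. It agrees to first order with the solution of (5.1), because $L$ has no odd kernel. Therefore the second order part of
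$$\mathcal E(h)+\tfrac12(\omega K+\eta K')\Phi$$
lies in the range of $\mathcal L$ on $\Sigma_\alpha$. This makes it orthogonal to $K\Phi$ and $K'\Phi$ for the measure $|\nabla\Phi|^{-2}e^{-|y|^2/2}\,d\Sigma_\alpha$.

Put $\xi_1=y_3\cos\alpha+y_4\sin\alpha$ and $\xi_2=-y_3\sin\alpha+y_4\cos\alpha$. On $\Sigma_\alpha$,
$$K\Phi=-(\beta_1\cos\theta-\beta_2\sin\theta)\,y_1y_2,\qquad K'\Phi=-(\beta_1\cos\theta-\beta_2\sin\theta)\,\xi_1\xi_2 .$$
For each $\theta$, the point $\Pi_ay$ is uniformly distributed on a sphere of radius $\sqrt{p_a}+O(1)$. So, as $\beta\to0$, the law of $(\theta,x)$ for the normalized measure tends, with all its moments, to the product of the uniform and standard Gaussian measures.

It follows that the second order parts of $\frac12\beta^2\omega$ and $\frac12\beta^2\eta$ are the coefficients of $y_1y_2$ and $\xi_1\xi_2$ in the second order part of $\Xi:=\beta_1R_1-\beta_2R_2$. This holds up to $o(\beta^4)$, uniformly in $\alpha$. With $\sigma_\pm=\beta_1^2\sigma_{11}\pm\beta_2^2\sigma_{22}$ and $X_\pm=\beta_1^2X_1\pm\beta_2^2X_2$, formula (4.6) gives
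$$\Xi=-\mathcal P_2\Big[\frac{41}{672}\beta^2\sigma_-+\frac18X_+\mathcal W\sigma_-+\frac1{16}X_-\sigma_+-\frac14\beta_1^2\beta_2^2(X_1-X_2)\mathcal W\sigma_{12}\Big].\tag{5.3}$$

*Step 2: the ingredients of (5.3).* Let $\ell_a=\langle\Pi_ay,e_3\rangle$, $\tilde\ell_a=\langle\Pi_ay,e_4\rangle$ and $Y_a=\langle S(y)\Pi_ay,\nabla\rangle$. To first order, $X_a=Z_a+Y_a-\varepsilon\gamma_a\partial_3$. Up to multiples of $\varepsilon^2$,
$$\sigma_{ab}=\phi_{ab}+\varepsilon(2\delta_{ab}\gamma_ay_3-\gamma_a\ell_b-\gamma_b\ell_a),$$
where $\phi_{ab}=\langle S(y)\Pi_ay,\Pi_by\rangle$, that is,
$$\phi_{ab}=\varepsilon\big(y_3\ell_a\ell_b+\ell_ay_b^2+\ell_by_a^2+\delta_{ab}y_3y_a^2\big)+\delta\big((-1)^b\tilde\ell_a+(-1)^a\tilde\ell_b\big)y_1y_2 .$$

We compute modulo constants. To first order, a homogeneous cubic $\phi$ satisfies
$$\mathcal P_3\phi=\phi-\mathcal S\phi-\tfrac12\Delta\phi,\qquad\mathcal P_2\phi=\mathcal S\phi,\qquad\mathcal P_1\phi=\tfrac12\Delta\phi,$$
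and a homogeneous quartic satisfies $\mathcal P_2\phi=\frac12\Delta\phi$. Since $\frac12\Delta\phi_{ab}=\varepsilon(\delta_{ab}\gamma_ay_3+\gamma_a\ell_b+\gamma_b\ell_a)$, we get, to first order,
$$\mathcal P_1\sigma_{ab}=3\varepsilon\delta_{ab}\gamma_ay_3,\qquad\mathcal P_2X_cy_3=\varepsilon(y_3\ell_c+y_c^2).\tag{5.4}$$
We also get $\mathcal P_2X_c\mathcal P_3\phi=\mathcal T_c\phi$ for cubics, where
$$\begin{aligned}\mathcal T_c&=[\mathcal S,Z_c]+\tfrac12[\Delta,Y_c]-\varepsilon\gamma_c\partial_3\\&=3\varepsilon\sum_{j,k}C_{jk}(y)\,\partial_{\Pi_ce_j}\partial_k+3\delta\big(\partial_{\Pi_ce_4}K+(-1)^c\partial_4(y_2\partial_1+y_1\partial_2)\big).\end{aligned}$$

*Step 3: the function $\omega_2$.* Let $\mu=\langle\Pi_1e_3,e_4\rangle=\sin\alpha\cos\alpha$. By Step 2, the coefficients of $\varepsilon\delta\,y_1y_2$ are as follows.

| Term | $a=b=c$ | $a=b\ne c$ | $a\neq b$ |
|---|---|---|---|
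| $\mathcal P_2X_c\mathcal P_1\sigma_{ab}$, from (5.4) | $0$ | $0$ | $0$ |
| $\mathcal P_2\sigma_{ab}$ and $\mathcal P_2X_c\mathcal P_2\sigma_{ab}$, from $\mathcal S\phi_{ab}$ | $-16\mu$ | $-16\mu$ | $16\mu$ |
| $\mathcal P_2X_c\mathcal P_3\sigma_{ab}$, from $\mathcal T_c\phi_{ab}$ | $-48\mu$ | $12\mu$ | $18\mu$ |

The terms in $\beta_1^2\beta_2^2$ cancel in (5.3). What remains is
$$\Big(\frac{41}{42}+2c_2+6c_3+4\Big)\mu\,(\beta_1^4-\beta_2^4)=\frac{493}{42}\,\mu\,(\beta_1^4-\beta_2^4).$$
Hence
$$\omega_2(\alpha)=\frac{493}{21}(\beta_1^2-\beta_2^2)\sin\alpha\cos\alpha+o(\beta^2),$$
which proves the first claim.

*Step 4: the function $\eta_2$.* The coefficient of $\varepsilon^2\xi_1\xi_2$ in $\Xi$ has the form $\beta_1^4\,b(\alpha,\beta_2/\beta_1)$, with $b$ continuous. So it suffices to show that $b(\pi/6,1)$ and $b(\pi/3,1)$ have opposite signs.

The map $x\mapsto(y_2,y_1,y_3,-y_4)$ preserves $\mathcal A_{\varepsilon,\delta}$. It exchanges the two indices, replaces $\alpha$ by $\pi/2-\alpha$, and reverses $K'$. Hence $b(\pi/3,1)=-b(\pi/6,1)$, and it remains to see that $b(\pi/6,1)\neq0$.

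By (5.4), the terms of (5.3) containing $c_1$ add up, for $\beta_1=\beta_2$, to
$$-\tfrac38c_1\beta_1^4\varepsilon^2\cos2\alpha\,(y_1^2+y_2^2+y_3^2).$$
They contribute $\frac3{16}c_1\sin4\alpha$ to $b(\alpha,1)$. At $\alpha=\pi/6$ this equals $63\sqrt3/640$.

All the other terms contribute an element of the ring $\mathbb Z[\frac1{42},\sqrt3]$. Indeed, this ring contains $\cos\frac\pi6$, $\sin\frac\pi6$, $c_0$, $c_2$, $c_3$, the numerical factors in (5.3), and the coefficients of $\mathcal A_{\varepsilon,\delta}$, $\sigma_{ab}$ and $X_a$. Moreover, on polynomials of degree at most $4$ we have
$$\mathcal P_d=\prod_{0\le k\le4,\ k\ne d}\frac{\mathcal A+k}{k-d}.$$
But $63\sqrt3/640$ is not in this ring, because of the factor $5$ in its denominator. So $b(\pi/6,1)\ne0$. $\square$

We now fix $p_1,p_2$ as in Propositions 4.2 and 5.1, with $\beta$ also small enough for (6.1) below. This fixes $l$.

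**Theorem 5.2.** *For every small $\varepsilon>0$ there is $\delta_0(\varepsilon)>0$ with the following property. If $0<\delta<\delta_0(\varepsilon)$, then there are $\omega\neq0$, $\alpha\in[\pi/6,\pi/3]$, and a smooth closed hypersurface $\Sigma=\{\Phi=0\}\subset\mathbb R^l$ on which $\mathcal H_{\mathcal D}(\Phi)=0$. Both $\omega$ and the $C^4$ distance from $\Sigma$ to $\Sigma_\alpha$ can be made as small as we wish. The field $K$ is not everywhere tangent to $\Sigma$.*

*Proof.* By (5.2) and Proposition 5.1, for small fixed $\varepsilon$ the solution of (5.1) has two properties at $\delta=0$. The derivative $\partial_\delta\omega$ does not vanish on $[\pi/6,\pi/3]$, and $\eta$ has opposite signs at the ends of this interval.

For this $\varepsilon$ consider the full equation $\mathcal H_{\mathcal D}(\Phi)+\eta K'\Phi=0$, with the same unknowns. By Lemma 3.1 it is $\mathcal G$-invariant, and it differs from (5.1) by $\delta^2$ times a smooth nonlinear operator. The implicit function theorem at $\delta=0$ gives solutions, continuous in $\alpha$, which differ from those of (5.1) by $O(\delta^2)$.

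So, for small $\delta>0$, we have $\omega\neq0$ on the whole interval, while $\eta$ changes sign. We choose $\alpha$ with $\eta=0$. Smoothness follows from elliptic regularity. The last claim holds for $\Sigma_\alpha$, and hence for nearby hypersurfaces. $\square$

## 6. Area-minimizing properties

Let $\Sigma$ be given by Theorem 5.2, with $\varepsilon=m^{-1/2}$ and $\delta=N^{-1/2}$ as in Section 3. Let $U$ be the bounded domain enclosed by $\Sigma$, and put
$$E=\pi^{-1}(U\times\mathbb R).$$
We fix a large ball $B\subset\mathbb R^l$, depending only on $p_1,p_2$. Throughout this section $\varepsilon$ is small, and $\delta$ is small in terms of $\varepsilon$.

In the variables $(y,\bar s)$, with $\bar s=s/\delta$, we have $\mathcal D=\partial_s+\mathcal D'$. By Lemma 3.1, the coefficients of $\mathcal D'$ on $\overline B\times\mathbb R$ are $C^2$-close to those of $\mathcal A_0+\partial_{\bar s}^2$. In particular $\mathcal D$ is elliptic there.

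### 6.1. The spiral

**Lemma 6.1.** *There are $\Lambda>1$ and a smooth function $\Phi$ on $\mathbb R^l$ with the following properties. We have $U=\{\Phi<0\}$, the set $\Sigma=\{\Phi=0\}$ is a regular level, and $\Phi=1$ outside a compact subset of $B$. The critical points of $\Phi$ in $U$ form the codimension two submanifold $\{\Phi=-1\}$, where $\Phi$ is minimal. The functions $\Psi_\lambda=e^{\lambda s}\Phi$ satisfy:*

1. *$\Phi\,\mathcal H_{\mathcal D}(\Psi_\Lambda)\ge0$ in $B\times\mathbb R$;*
2. *for $\lambda\in\{0,1\}$, $\mathcal H_{\mathcal D}(\Psi_\lambda)>0$ at the points of $U\times\mathbb R$ where $d\Psi_\lambda\ne0$.*

*Proof.* We begin with $\Sigma_\alpha$. Let $\Upsilon$ be a diffeomorphism of $\mathbb R^2$, $O(\beta)$-close to the identity, taking the curve $F=h_0\nu+h_0'\tau$ to the unit circle. Put $\Phi_0=|\Upsilon(F)|^2-1$. As $\beta\to0$ we have, on $\{\Phi_0\le0\}$,
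$$\mathcal A_0\Phi_0\to8-4|F|^2,\qquad\|\nabla^2\Phi_0\|\to4,$$
where the norm is the operator norm in $\mathbb R^l$. Away from $F=0$, the function $\mathcal H_{\mathcal A_0}(\Phi_0)$ of $F$ tends to $4-4|F|^2$ in $C^1$, and it vanishes on the curve. So, for small $\beta$,
$$\mathcal H_{\mathcal A_0}(\Phi_0)\ge3|\Phi_0|\ \text{ if }-\tfrac12\le\Phi_0\le0,\qquad\mathcal A_0\Phi_0-\|\nabla^2\Phi_0\|\ge3|\Phi_0|\ \text{ if }\Phi_0\le-\tfrac12 .\tag{6.1}$$

We truncate $\Phi_0$ smoothly so that it equals $1$ on $\{\Phi_0\ge2\}$. We then compose it with a diffeomorphism, $C^3$-close to the identity, which takes $\Sigma$ to $\Sigma_\alpha$. This defines $\Phi$. Now
$$e^{-\lambda s}\mathcal H_{\mathcal D}(\Psi_\lambda)=\lambda\Phi+\mathcal N,\qquad\mathcal N=e^{-\lambda\delta\bar s}\,\mathcal H_{\mathcal D'}(e^{\lambda\delta\bar s}\Phi).$$
For $0<\lambda\delta\le1$, the function $\mathcal N(y)$ is uniformly bounded on $B$ and uniformly $C^1$ near $\Sigma$. It vanishes on $\Sigma$ by Theorem 5.2. So $|\mathcal N|\le C|\Phi|$, with $C$ independent of $\lambda,\varepsilon,\delta$. This gives (1) with $\Lambda=C+1$.

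For $\lambda\in\{0,1\}$, the inequalities (6.1) persist in the form $\mathcal N\ge2|\Phi|$ on $U$. Near $\Sigma$ this follows from $C^1$-closeness and the vanishing of $\mathcal N$ on $\Sigma$. This gives (2). $\square$

**Proposition 6.2.** *The set $E$ is a minimizer, and $\partial E\setminus\{0\}$ is a smooth non-characteristic hypersurface.*

*Proof.* Since $|\zeta|^2+|t|\le C|w|^2$ on $E$, we have $\overline E\setminus O=\{0\}$. Let $\Psi=\Psi_\Lambda\circ\pi$. Over $B\times\mathbb R$ we have $\nabla_h\Psi\ne0$, by ellipticity of $\mathcal D$. Elsewhere in $O$ we have $\Psi=|w|^{2\Lambda}$. So $\partial E\cap O$ is smooth and non-characteristic.

The maps (3.1) preserve $E$ and multiply perimeter by $r^{2n+1}$. Hence $E$ has locally finite perimeter, with no mass at the origin.

The field $V=\nabla_h\Psi/|\nabla_h\Psi|$ is smooth on $O$. Over $B\times\mathbb R$ we have $\Psi\operatorname{div}V\ge0$ by Lemma 6.1 (1). Elsewhere $\operatorname{div}V=(2N-1)/|w|>0$. Lemma 2.1 applies. $\square$

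### 6.2. A smooth complete minimizer

**Proposition 6.3.** *There are an open set $U'\subset U$ of full measure and a smooth proper function $u:U'\to[0,\infty)$ such that $E^*=\pi^{-1}\{y\in U',\ s>u(y)\}$ is a minimizer.*

*Proof.* We give $B\times\mathbb R$ the Riemannian metric dual to $\Gamma_{\mathcal D}$, for which $\partial_s$ is a Killing field. The map $\pi$ is a proper submersion over $B\times\mathbb R$. By Lemma 3.1 and (3.1), the perimeter of a lifted set is a weighted perimeter in $B\times\mathbb R$. The weight is $e^f$, with $f=(n+\frac12)s+f_0(y)$ and $f_0$ smooth. Unit vector fields lift to unit horizontal fields, and the divergence of the lift has the sign of the weighted divergence.

Let $H(u)$ be the weighted divergence of the unit field along $\nabla(u(y)-s)$. This is a quasilinear elliptic operator whose coefficients do not depend on the values of $u$. Put $\varphi=-\log|\Phi|$ on $U$. By Lemma 6.1,
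$$H(\varphi)>0\ge H(\varphi/\Lambda).$$

*Step 1: a gradient bound.* We follow Korevaar's method [Ko]. Consider a graph with $H(u)=k(y)$. Let $\Theta>0$ be the component of $\partial_s$ along its upward normal, and let $\Delta_f$ be its weighted Laplacian. Vertical translates solve the same equation, so the Jacobi equation gives $\Delta_f\Theta\le C\Theta$. We also have $|\Delta_fs|\le C$. There is $c>0$ such that the tangential gradient of $s$ has length at least $c$ wherever $\Theta\le c$.

Let $\chi=e^{-\lambda s}-a$ with $a\ge0$. At an interior positive maximum of $\chi/\Theta$ we have $\Delta_f\chi\le C\chi$. If $\lambda^2c^2>C\lambda+C$, this forces $\Theta>c$ at that point. Hence
$$\chi/\Theta\le\max\big\{c^{-1}\sup\chi^+,\ \sup\nolimits_{\partial}(\chi^+/\Theta)\big\},\tag{6.2}$$
where $\partial$ is the boundary of the graph. The constants depend only on the ambient data and on $\|k\|_{C^1}$. A lower bound for $\Theta$ is an upper bound for $|\nabla u|$.

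*Step 2: construction of $u$.* For $j\ge1$ we solve $H(u)=\vartheta H(\varphi)$ in the smooth domain $U_j=\{\varphi<j\}$, with $u=0$ on $\partial U_j$, for $\vartheta\in[0,1]$. For $\vartheta=1$ the solution is $\varphi-j$. By comparison, every solution satisfies
$$\varphi-j\le u\le(\varphi-j)/\Lambda .$$
This bounds $u$ and its gradient on the boundary. Then (6.2) with $a=0$ bounds the gradient everywhere. The linearized operator has no zeroth order term, so the continuity method [GT, Chs. 13 and 17] gives a solution for $\vartheta=0$.

Let $u_j$ be this solution minus its minimum. Its boundary value is at least $j/\Lambda$. Given $L$, apply (6.2) with $a=e^{-\lambda(L+1)}$. For large $j$ it shows that the functions $\min(u_j,L)$, extended by $L$ outside $U_j$, are uniformly Lipschitz. So a subsequence of $u_j$ converges to a continuous function $u:\overline U\to[0,\infty]$, with $\min u=0$ and $u=\infty$ on $\Sigma$. On $U'=\{u<\infty\}$ the convergence is locally smooth, $u$ is proper, and $H(u)=0$.

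*Step 3: minimality.* Define a unit horizontal field $V_j$ on $O$ as follows. Over $U_j\times\mathbb R$ it is the lift of the direction of $\nabla(u_j-s)$. Over $(U\setminus U_j)\times\mathbb R$ it is the lift of the direction of $\nabla\Phi$. Outside $E$ it is the field $V$ of Proposition 6.2.

The divergence is non-negative in each piece, by Lemma 6.1. The field is continuous across $\partial E\cap O$. Across $\partial U_j\times\mathbb R$ its outward component jumps up to $1$. So $\operatorname{div}V_j\ge0$ as a distribution on $O$.

A weak-$*$ limit of the $V_j$ has length at most $1$ and non-negative divergence. Over $U'\times\mathbb R$ it is the lift of the direction of $\nabla(u-s)$, which is divergence free. By Lemma 2.1, $E^*$ is a minimizer.

*Step 4: $U'$ has full measure.* The epigraph of $u$ minimizes weighted perimeter in $B\times\mathbb R$. So does the limit $U'\times\mathbb R$ of its downward translates. Let $Z\times\mathbb R$, with $Z\subset\overline U$, be the support of the perimeter of this limit.

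We use a standard fact about Riemannian minimizing boundaries: if such a boundary lies locally on one side of a smooth hypersurface, then it is smooth near any point of contact [S2, §§36–37]. By the strong maximum principle, $Z$ coincides with $\Sigma$ near each point of $Z\cap\Sigma$. Hence $Z\cap U$ is compact.

Suppose that $Z\cap U$ is not empty. It carries perimeter, so it is not contained in the codimension two set $\{\Phi=-1\}$. At a maximum of $\Phi$ on $Z\cap U$, the minimizing boundary touches a regular level set of $\Phi$ from the inside. This contradicts Lemma 6.1 (2) with $\lambda=0$. So $Z\subset\Sigma$. Since $U$ is connected and $U'\neq\emptyset$, the set $U\setminus U'$ is null. $\square$

## 7. Main result

For a splitting $\mathbb C^n=\mathbb C^m\times\mathbb C^N$, let $\mathsf R_\phi(\zeta,w,t)=(e^{i\phi}\zeta,w,t)$. These rotations are isometric automorphisms of $\mathbb H^n$.

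**Theorem 7.1.** *There is $n_0$ such that, for every $n\ge n_0$, there are a splitting $n=m+N$, a number $\omega\neq0$, and perimeter minimizers $E^*\subset E\subset\mathbb H^n$ with the following properties.*

1. *$\partial E\setminus\{0\}$ is a smooth hypersurface without characteristic points.*
2. *$r\cdot E=\mathsf R_{\omega\log r}(E)$ for all $r>0$, and the sets $\mathsf R_\phi(E)$ form a non-constant closed curve in $L^1_{loc}$.*
3. *The blow-ups of $E$ at the origin are exactly the sets $\mathsf R_\phi(E)$, and so are its blow-downs. None of them is a cone.*
4. *$\partial E^*$ is a smooth, complete, properly embedded hypersurface without characteristic points. The blow-downs of $E^*$ are exactly the sets $\mathsf R_\phi(E)$.*

*Proof.* The number $l$ was fixed in Section 5. Choose $m_0$ so that $\varepsilon=m^{-1/2}$ is small enough for Sections 5 and 6 whenever $m\ge m_0$. Given $n$, take $m\in[m_0,m_0+2^l)$ such that $N=n-m$ is a multiple of $2^l$. Only finitely many values of $m$ occur, so $\delta=N^{-1/2}$ is small enough for all large $n$. Theorem 5.2 and Propositions 6.2 and 6.3 then give $\omega$, $E$ and $E^*$, and they prove (1).

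The identity in (2) is the invariance of $E$ under (3.1). The rotation $\mathsf R_\phi$ fixes $s$ and acts on $y$ as the flow of $K$ at time $2\phi$. Since $K$ is not everywhere tangent to $\Sigma$, the curve $\phi\mapsto\mathsf R_\phi(E)$ is not constant. As $\omega\ne0$, statement (3) follows from (2).

The set $\partial E^*$ is the lift of the graph of $u$. It is smooth and non-characteristic because $\mathcal D$ is elliptic. It is closed in $\mathbb H^n$, and hence complete, because $u$ is proper and non-negative. Finally,
$$\mathsf R_{-\omega\log r}(r\cdot E^*)=\pi^{-1}\{y\in U',\ s>u(y)+2\log r\}.$$
Since $U'$ has full measure in $U$, these sets converge to $E$ in $L^1_{loc}$ as $r\to0$. This proves (4). $\square$

**Corollary 7.2.** *Let $n\ge n_0$. There is no real function $\mathcal F$ on the class of perimeter minimizers of $\mathbb H^n$ such that $r\mapsto\mathcal F(r\cdot E)$ is monotone for every minimizer $E$, and constant only when $E$ is a cone.*

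*Proof.* For the set $E$ of Theorem 7.1 this function is periodic in $\log r$. If it is monotone, then it is constant. But $E$ is not a cone. $\square$

**Remark 7.3.** For Korányi or Carnot–Carathéodory balls $B_r$ centred at the origin, the ratio $P(E;B_r)/r^{2n+1}$ of the spiral is constant. So the example does not rule out a bare monotonicity inequality. It rules out the conclusion for which such an inequality is used, namely that blow-ups and blow-downs are cones.
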